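\documentclass[10pt,letterpaper]{revtex4}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\brho}{\boldsymbol{\rho}}
\newcommand{\Lp}{{\cal L}_+}
\newcommand{\Lm}{{\cal L}_-}

\begin{document}

\title{Exact Exponent of the Amplitude Tail in Multiple Filamentation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the probability density function (PDF) of the light amplitude $h$ in
an amplifying Kerr medium with weak amplifier noise and with linear and
two-photon absorption of size $\epsilon$. We prove that, as $\epsilon\to0$, the
steady-state PDF decays as $h^{-5+o(1)}$ over an exponentially long range of
amplitudes. Moments up to the fourth stay bounded and all higher moments
diverge exponentially. The same exponent holds without noise for a Gaussian
random input beam. The upper bound follows from the power balance. The lower
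bound is produced by collapsing filaments, for which we control both the
evolution and the probability of formation.

{\small OCIS codes: (190.0190) Nonlinear optics; (260.5950) Self-focusing}
\end{abstract}

\maketitle

A laser beam far above the self-focusing threshold of a Kerr medium breaks into
filaments, which collapse at random places until absorption stops them
\cite{Sulem,DNPZ}. This is a basic example of strong turbulence, where rare and
nearly singular events govern the large fluctuations. For the forced Burgers
equation that picture yields the exponent of a PDF tail \cite{EKMS}. In this
Letter we find the corresponding exponent for the amplitude of light.

Lushnikov and Vladimirova \cite{LV} argued from the self-similar shape of a
filament that the tail is ${\cal P}(h)\simeq Const\,h^{-5}H_{max}(h)$, where
$H_{max}(h)$ is the probability that a filament peaks above $h$. They measured
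$H_{max}$ in simulations, found it non-universal, and obtained $h^{-6}$ as a
crude fit to the product. The exponent was therefore left undetermined. Related
arguments exist for the quintic equation in one dimension \cite{IT,CL}, and
later studies of collapse turbulence use simulations or instanton calculus
\cite{JPR,BSG,Ruf}. Rigorous results describe single collapses
\cite{MR,MRS,Dar,FSZ}, show that noise can trigger blowup \cite{dBD}, or treat
steady states of the defocusing equation \cite{KS}. We know of no earlier proof
of a power tail in the steady state.

We use the regularized nonlinear Schr\"odinger equation (RNLS) of \cite{LV},
with amplifier noise added:
\begin{equation}\label{rnls}
i\partial_z\psi+(1-ia\epsilon)\nabla^2\psi+(1+ic\epsilon)|\psi|^2\psi
=i\epsilon b\psi+i\eta,\qquad
\eta=\sigma\sum_{\bf k}g_{\bf k}e^{i{\bf k}\cdot{\bf r}}\dot W_{\bf k}(z).
\end{equation}
The absorption coefficients $a,c>0$ and the gain $b\ge0$ are fixed and
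arbitrary. The point ${\bf r}=(x,y)$ lies in a periodic square of any fixed
size, which we rescale to $[-\pi,\pi]^2$. The $W_{\bf k}$ are independent complex
Brownian motions, and $g_{\bf k}(1+|{\bf k}|)^s$ lies between two positive
constants for some $s>4$. The scaling $\sigma^2=\epsilon$ makes the noise power
proportional to the gain, and we also allow weaker noise. Some such perturbation
is needed for a statement about all steady states: at $\sigma=0$ the uniform
wave $|\psi|^2=b/c$ is a steady state with no tail.

Let $\|\cdot\|_q$ be the $L^q$ norm, $\|\cdot\|=\|\cdot\|_2$, and
$(f,g)={\rm Re}\int f\bar g$. Solutions of (\ref{rnls}) are global in $H^1$ and
lie in $H^2$ for almost every $z$. Indeed, the power balance bounds
$\int\|\psi\|_4^4dz$, and $\|\psi\|_6^6\le C\|\psi\|_4^4\|\psi\|_{H^1}^2$ then
closes the $H^1$ estimate. By a steady state we mean any invariant probability
measure on $H^1$. One exists by the Bogolyubov--Krylov argument, as in
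\cite{KS}.

For $\epsilon=\sigma=0$ we have the nonlinear Schr\"odinger equation (NLS)
$i\partial_z\psi+G(\psi)=0$, with $G(\psi)=\nabla^2\psi+|\psi|^2\psi$. It
conserves the momentum, the power $N=\|\psi\|^2$ and the Hamiltonian
$H=\|\nabla\psi\|^2-\frac12\|\psi\|_4^4$. Let $R(\rho)$, $\rho=|\brho|$, be the
positive soliton on the plane, $G(R)=R$. Put $N_c=\|R\|^2$,
$M=\|\rho R\|^2/4$, $\Lambda=1+\brho\cdot\nabla$, $\Lp=-\nabla^2+1-3R^2$ and
$\Lm=-\nabla^2+1-R^2$. We use two known inequalities for
$\xi=\xi_1+i\xi_2\in H^1(\mathbb{R}^2)$:
\begin{align}
(\Lp\xi_1,\xi_1)+(\Lm\xi_2,\xi_2)&\ge c_1\|\xi\|_{H^1}^2
&&\text{if }\xi_1\perp R,\rho^2R,\brho R;\ \ \xi_2\perp\Lambda^2R,
\label{wein}\\
{\cal B}(\xi)\equiv\|\nabla\xi\|^2+\int\rho RR'(3\xi_1^2+\xi_2^2)&\ge c_1X^2
&&\text{if }\xi_1\perp R,\Lambda R,\brho R;\ \
\xi_2\perp\Lambda R,\Lambda^2R,\nabla R,\label{spec}
\end{align}
where $X^2=\|\nabla\xi\|^2+\int e^{-\rho}|\xi|^2$. The first follows from
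\cite{Wein,Kwong}. The second is the spectral property of Merle and Rapha\"el,
whose published proof in two dimensions is numerically assisted \cite{FMR,YRZ}.
Both remain true without the orthogonality conditions if a multiple of the
squares of those scalar products is added on the left. Throughout, $c_1$ and $C$
are positive constants that do not depend on $\epsilon$, $\sigma$, $h$ or the
steady state, and $o(\cdot)$ refers to $\epsilon\to0$.

Let $\langle\cdot\rangle$ be the average over the box and the steady state, and
let ${\cal P}(h)=\langle\delta(|\psi|-h)\rangle$. For an ergodic state this is the
average over ${\bf r}$ and $z$ used in \cite{LV}. Our main result is the
following. \emph{There is $\delta_0>0$, depending only on $s$, such that for
$0<\delta\le\delta_0$, $\epsilon^{1+\delta}\le\sigma^2\le\epsilon$ and small
enough $\epsilon$, every steady state obeys}
\begin{equation}\label{main}
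h_\epsilon^{-\epsilon^{\delta/2}}\,h^{-4}\le\int_h^{2h}{\cal P}(h')\,dh'\le Ch^{-4}
\qquad\text{for}\quad
\epsilon^{-1}\le h\le h_\epsilon\equiv\exp(\epsilon^{-1+3\delta}).
\end{equation}
Thus the log-log plot of ${\cal P}$, averaged over octaves, departs from a line
of slope $-5$ by a vanishing fraction of its length. Setting $h=h_\epsilon$ also
gives the second of the bounds
\begin{equation}\label{mom}
\langle|\psi|^p\rangle\le C\quad(0<p\le4),\qquad
\langle|\psi|^p\rangle\ge\exp\big[(p-4-o(1))\,\epsilon^{-1+3\delta}\big]
\quad(p>4).
\end{equation}
For $\sigma^2=\epsilon$ one may take $\delta$ arbitrarily small.

The upper bounds are immediate. It\^o's formula, with $\E$ the ensemble mean,
gives
\begin{equation}\label{balance}
\frac{d}{dz}\E N\le-2\epsilon\,\E\big(a\|\nabla\psi\|^2+c\|\psi\|_4^4-bN\big)
+C\sigma^2\le\epsilon\,\E\big(C-N-c\|\psi\|_4^4\big).
\end{equation}
Hence $\E N\le C$ and $\langle|\psi|^4\rangle\le C$ in a steady state, and
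Chebyshev's inequality gives the right side of (\ref{main}).

We now prove the lower bound. It rests on a comparison of two scales. A filament
with a small wavefront curvature $\mu_0$ carries an excess power of order
$\mu_0^2$. Modulation theory \cite{FL} suggests that it then collapses until
$\ln h\sim\mu_0^3/\epsilon$, and we prove this as a lower bound up to logarithms.
We then show that the logarithm of the probability of creating it is at least of
order $-\mu_0^5/\sigma^2$, again up to logarithms. This is much smaller in size
than $\ln h$, so it does not affect the exponent. We set
\[
\mu_0=\epsilon^\delta\ln(1/\epsilon),\qquad A=\ln^2(1/\epsilon),\qquad
\nu=\frac1{5s+5},\qquad \delta_0=\frac{\nu}{100s}.
\]

Two tools are used repeatedly. Splitting the Fourier series at
$|{\bf k}|=1/\epsilon$, as in \cite{BG}, gives on any periodic square of side at
least $2\pi$
\begin{equation}\label{bg}
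\|f\|_\infty^2\le C\ln(1/\epsilon)\|f\|_{H^1}^2+C\epsilon^2\|\nabla^2f\|^2 .
\end{equation}
Next, let $\zeta$ solve $\partial_z\zeta=(i+a\epsilon)\nabla^2\zeta+\eta$, with
$\zeta=0$ at the start of the interval under consideration. Since
$\|\zeta\|_{H^3}^2-C\sigma^2z$ is a supermartingale, on an interval of length at
most $\epsilon^{-6\delta}$ we have, with probability $1-o(1)$,
\begin{equation}\label{zeta}
\sup_z\|\zeta\|_{H^3}\le\epsilon^{2/5}.
\end{equation}

Our first step is to find the contribution of one filament. We adapt the
decomposition and the local virial argument of Merle and Rapha\"el \cite{MR}.
Because $\Lp$ is invertible on radial functions, the equation
$\nabla^2P-P+\beta\rho^2P/4+P^3=0$ can be solved order by order in $\beta$,
starting from $R$, with exponentially decaying coefficients. Let $P_\beta$ be the
sum through order $\lceil1/\delta\rceil$, cut off smoothly between $\rho=A$ and
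$\rho=2A$. For $|\beta|\le C\mu_0^2$ it solves the equation up to $O(\epsilon)$.
So for $0\le\mu\le2\mu_0$ the profile $Q=Q_\mu=P_{\mu^2}e^{-i\mu\rho^2/4}$ obeys
\begin{equation}\label{prof}
G(Q)=Q-i\mu\Lambda Q+O(\epsilon)
\end{equation}
in every Sobolev norm with polynomial weights. Also $Q\to R$ and
$\partial_\mu Q\to-i\rho^2R/4$, with all derivatives, uniformly with the weight
$e^{\rho/2}$. Pairing (\ref{prof}) with $\Lambda Q$ and with $\partial_\mu Q$
gives
\begin{equation}\label{NH}
H(Q_\mu)=O(\epsilon),\qquad N(Q_\mu)=N_c+M\mu^2+o(\mu_0^2).
\end{equation}
We call $U=e^{i\theta_0}L_0^{-1}Q_{\mu_0}({\bf r}/L_0)$ a seed if
$1/(3A)\le L_0\le1/A$. Let ${\cal V}(h)$ be the volume of the set of points
$({\bf r},z)$ where $h<|\psi|<2h$. \emph{If $\|\psi(0)-U\|_{H^1}\le\mu_0^3$ for a
seed $U$, and (\ref{zeta}) holds for $0\le z\le1/\mu_0$, then already on this
interval}
\begin{equation}\label{vol}
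{\cal V}(h)\ge c_1h^{-4}\qquad\text{for}\quad\epsilon^{-1}\le h\le h_\epsilon .
\end{equation}

To prove this, write
\[
\psi-\zeta=\frac{e^{i\theta}}{L}v(\brho,\tau),\qquad
\brho=\frac{{\bf r}-{\bf r}_0}{L},\qquad d\tau=\frac{dz}{L^2},\qquad
v=Q_\mu+\xi .
\]
The implicit function theorem fixes $L$, $\theta$, ${\bf r}_0$ and $\mu$ through
\begin{equation}\label{orth}
(\xi,\rho^2Q)=(\xi,\brho Q)=(\xi,i\Lambda Q)=(\xi,i\Lambda^2Q)=0 .
\end{equation}
Initially $\|\xi\|_{H^1}+|\mu-\mu_0|+|L/L_0-1|=O(\mu_0^3)$. We work on the
longest interval of $\tau$ on which
\begin{equation}\label{boot}
\tau\le\tau_*\equiv\frac{\mu_0^2}{\epsilon A},\qquad z\le\frac1{\mu_0},\qquad
2AL\le2.5,\qquad\|\xi\|_{H^1}+|\mu-\mu_0|\le c_1\mu_0,
\end{equation}
with $c_1$ small, and show that it extends to $\tau_*$. The third condition keeps
$Q$ inside the box. To apply (\ref{wein}) and (\ref{spec}) we cut $\xi$ off
between $\rho=2.5/L$ and $3/L$. This costs $O(L^2\mu_0^2)$ in the gradient term,
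and the outer piece contributes positively. The Poincar\'e and Sobolev
inequalities bound exponentially weighted $L^q$ norms of $\xi$ by $CX$, and give
$\|\xi\|_4^4\le C\mu_0^2(X^2+L^2\mu_0^2)$.

With $\gamma=-L_\tau/L$, $\omega=\theta_\tau$ and
${\bf V}=\partial_\tau{\bf r}_0/L$, equation (\ref{rnls}) becomes
\begin{equation}\label{resc}
iv_\tau+G(v)-\omega v+i\gamma\Lambda v-i{\bf V}\cdot\nabla v
=i(a\epsilon\nabla^2v+F),
\end{equation}
where $F=(i-c\epsilon)|v+\hat\zeta|^2(v+\hat\zeta)-i|v|^2v
+\epsilon bL^2(v+\hat\zeta)$ and $\hat\zeta$ is $\zeta$ rescaled like $v$. We have
$|\hat\zeta|+|\nabla\hat\zeta|\le CL\epsilon^{2/5}$, so (\ref{bg}) gives
\[
\|F\|\le C\kappa,\qquad\|F\|_{H^1}\le C\kappa(1+\epsilon^2\|\nabla^2v\|^2),
\qquad\kappa\equiv\epsilon\ln(1/\epsilon)+\epsilon^{1/3}L .
\]
Let $E=H(v)$, ${\bf p}={\rm Im}\int\bar v\nabla v$ and
$Y=|E|+|{\bf p}|+\kappa+L\mu_0$. Expanding $E$ and ${\bf p}$ about $Q$, with
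(\ref{prof})--(\ref{NH}) and (\ref{orth}), we find
\begin{equation}\label{dirs}
|(\xi_1,R)|+|(\xi_2,\nabla R)|\le o(X)+CY .
\end{equation}
Now pair (\ref{resc}) with $i\rho^2Q$, $i\brho Q$, $\Lambda Q$ and $\Lambda^2Q$,
and remove $\xi_\tau$ by differentiating (\ref{orth}). Up to errors
$o(X)+O(\kappa)$ this gives
\begin{gather*}
M(\gamma-\mu)=(\xi_2,\Lambda R),\qquad N_c{\bf V}=-4(\xi_2,\nabla R),\qquad
M\mu_\tau=2(\xi_1,R),\\
\tfrac14(\rho^2R,\Lambda^2R)\mu_\tau+\|\Lambda R\|^2(\omega-1)
=(\xi_1,\Lp\Lambda^2R).
\end{gather*}
Therefore
\begin{equation}\label{mod}
|\gamma-\mu|\le C(X+\kappa),\qquad
|{\bf V}|+\Big|\omega-1-\frac{(\xi_1,\Lp\Lambda^2R)}{\|\Lambda R\|^2}\Big|
\le o(X)+CY .
\end{equation}
In particular $\mu_0/2\le\gamma\le2\mu_0$. So $L$ decays exponentially in $\tau$,
the second and third conditions in (\ref{boot}) hold strictly, and
\begin{equation}\label{ints}
\kappa\le\mu_0^4,\qquad\int\kappa\,d\tau=o(\mu_0^2),\qquad
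\int L^2\mu_0^2\,d\tau=o(\mu_0).
\end{equation}

We need the equation for $\mu$ to second order in $\xi$. Write
$E=H(Q)-2(G(Q),\xi)+\|\nabla\xi\|^2-D$, where $D$ collects the terms of
$\frac12\|Q+\xi\|_4^4$ of degree at least two in $\xi$. Vary $Q$ in the direction
$\Lambda Q$ with $\xi$ fixed. Then $H(Q)$ changes at the rate $2H(Q)$, $G(Q)$ at
the rate $(2+\Lambda)G(Q)$, and $D$ at a rate $\dot D$. This gives the identity
\[
(G(v),\Lambda Q)=-E+(\Lambda G(Q),\xi)+\|\nabla\xi\|^2-D+\tfrac12\dot D .
\]
By (\ref{prof}) and (\ref{orth}), the second term on the right is
$(\xi,\Lambda Q)+O(\epsilon)$. The last three terms add up to
${\cal B}(\xi)+o(X^2)+O(L^2\mu_0^2)$. Since $(i\Lambda v,\Lambda Q)=0$ by
(\ref{orth}), the pairing of (\ref{resc}) with $\Lambda Q$ and the bounds
(\ref{mod}) yield
\begin{gather*}
(M+o(1))\mu_\tau=-E+\tilde{\cal B}(\xi)+o(X^2)+O(XY+\kappa+L^2\mu_0^2),\\
\tilde{\cal B}(\xi)={\cal B}(\xi)
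-\frac{(\xi_1,\Lp\Lambda^2R)(\xi_1,\Lambda R)}{\|\Lambda R\|^2}.
\end{gather*}
Split $\xi_1=f+t\Lambda R$ with $f\perp\Lambda R$. On real functions ${\cal B}$ is
the form of the operator $\frac12[\Lp,\Lambda]$, and $\Lp\Lambda R=-2R$. Hence
\[
{\cal B}(\xi)={\cal B}(f+i\xi_2)+t(f,\Lp\Lambda^2R)+2t^2\|\Lambda R\|^2,
\qquad\text{so}\qquad\tilde{\cal B}(\xi)={\cal B}(f+i\xi_2).
\]
The first condition in (\ref{orth}) gives $|t|\le C|(f,\rho^2R)|+o(X)$. Thus
(\ref{spec}), (\ref{orth}) and (\ref{dirs}) imply
$\tilde{\cal B}\ge c_1X^2-CY^2$. Because $|E|=o(1)$, the term $E^2$ is absorbed by
$E$ whatever its sign. For a large enough constant $C_0$ we obtain
\begin{equation}\label{virial}
\mu_\tau\ge-C(\hat E+\kappa+L^2\mu_0^2),\qquad
\hat E\equiv\max(E+C_0|{\bf p}|^2,0).
\end{equation}

NLS conserves $N$, $E/L^2$ and ${\bf p}/L$, so only the right side of
(\ref{resc}) changes them:
\[
N_\tau\le C\kappa,\qquad
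E_\tau+2\gamma E\le-\tfrac12a\epsilon\|\nabla^2v\|^2+C\kappa,\qquad
|{\bf p}_\tau+\gamma{\bf p}|\le C\epsilon\|\nabla^2v\|+C\kappa .
\]
It follows that $\hat E_\tau\le-\mu_0\hat E+C\kappa$, with
$\hat E(0)=O(\mu_0^3)$. By (\ref{ints}), $\hat E=O(\mu_0^3)$ and
$\int\hat E\,d\tau=o(\mu_0)$. Then (\ref{virial}) gives
$\mu\ge(1-o(1))\mu_0$, while $N\le N_c+(M+o(1))\mu_0^2$.

Finally expand $N+H$ about $Q$. The linear term is $O(\epsilon)$ by (\ref{prof})
and (\ref{orth}). Using (\ref{wein}), (\ref{NH}) and (\ref{dirs}),
\[
M\mu^2+c_1\|\xi\|_{H^1}^2\le N-N_c+E+CE^2+o(\mu_0^2)\le(M+o(1))\mu_0^2,
\]
where we used $E+CE^2\le2\hat E$. Together with the lower bound on $\mu$, this
gives $\|\xi\|_{H^1}+|\mu-\mu_0|=o(\mu_0)$. So (\ref{boot}) persists up to
$\tau_*$, and there $\ln(L_0/L)\ge\mu_0\tau_*/2\gg\ln h_\epsilon$.

Since $v\to R$ in $L^2$, the set where $1.1<|v|<1.3$ has area at least $c_1$. On
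this set $h<|\psi|<2h$ as long as $2/3\le hL\le1$. With $dz=-L\,dL/\gamma$ we get
${\cal V}(h)\ge c_1\int_{2/(3h)}^{1/h}L^3dL/\gamma$, which proves (\ref{vol}).
This last integral is the scaling argument of \cite{LV}.

Our second step is to bound from below the probability that the steady state
produces a seed. Add to $\partial_z\psi$ a force $f$ that may depend on the past.
This is a shift of the noise, whose relative entropy is at most
\begin{equation}\label{cost}
{\cal C}=C\sigma^{-2}\,\E\int\|f\|_{H^s}^2\,dz
\end{equation}
by Girsanov's theorem \cite{Lehec}. By the entropy inequality, an event that has
probability at least $1/2$ with the force has probability at least
$\frac14e^{-2{\cal C}}$ without it. It is therefore enough to steer the beam to a
seed cheaply. We first empty the box. We then move slowly along a path of
standing waves while stabilizing it by feedback, in the spirit of the
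quasi-static control of Coron and Tr\'elat \cite{CT}.

To empty the box, let $\Pi_J$ be the projection on $|{\bf k}|\le J$, and take
$f=-\Gamma\Pi_J\psi$ with $J=\epsilon^{-1/(4s+4)}$ and $\Gamma=a\epsilon J^2$.
Since $a\epsilon\|\nabla\psi\|^2+\Gamma\|\Pi_J\psi\|^2\ge\Gamma N$, the drift of
$N$ is at most $-a\epsilon\|\nabla\psi\|^2-\Gamma N/2+C\epsilon$. Hence
$\E N\le CJ^{-2}$ after the distance $4\Gamma^{-1}\ln J$. Averaging over a further
distance $1/\Gamma$, we find a non-random point $z_1$ where also
$\E\|\nabla\psi\|^2\le C$.

The drift of $H$ is at most
\[
-a\epsilon\|\nabla^2\psi\|^2-2\Gamma\|\nabla\Pi_J\psi\|^2
+C\epsilon\big(1+\|\nabla\psi\|^2+\|\psi\|_6^6\big)
+2\Gamma\|\psi\|_4^3\|\Pi_J\psi\|_4 .
\]
Recall that $\|\psi\|_6^6\le CN^2\|\psi\|_{H^2}^2$ and
$\|\psi\|_4^4\le CN\|\psi\|_{H^1}^2$. While $N$ stays below a small constant,
$N+H$ is therefore comparable to $\|\psi\|_{H^1}^2$ and has drift at most
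$-c_1\Gamma(N+H)+C\epsilon$. On the interval from $z_1$ to
$z_2=z_1+C\Gamma^{-1}\ln J$, the chance that $N$ reaches that constant is
$O(J^{-2}\ln J)$, because $N-C\epsilon z$ is a supermartingale. Apart from this
event, the mean of $\|\psi(z_2)\|_{H^1}^2$ is $O(J^{-2})$. So
\begin{equation}\label{empty}
\|\psi(z_2)\|_{H^1}\le\epsilon^\nu\quad\text{with probability }1-o(1).
\end{equation}
Here $z_2=o(1/\epsilon)$, and the cost is at most
$C\sigma^{-2}\Gamma J^{2s}\le C\epsilon^{-1/2-\delta}$.

Next we construct the path. Consider real solutions of
$\nabla^2\phi-\omega\phi+\phi^3=0$ that are even in $x$ and in $y$ and symmetric
under their exchange. (Monotone branches of this kind on a rectangle were studied
in \cite{Shi}.) The constants $\phi=\sqrt\omega$ connect $0$ to the point
$\omega=1/2$, where the linearization has the simple kernel $\cos x+\cos y$. Let
${\cal K}$ be the set of positive nonconstant solutions with
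$q=-\partial_x\phi\ge0$ for $0<x<\pi$. On this strip
$(\nabla^2-\omega+3\phi^2)q=0$, and $q$ vanishes on the edges. By the maximum
principle and Hopf's lemma, $q>0$ and ${\cal K}$ is open in the set of solutions.
Multiplying by $\sin x$ and integrating over the strip gives
\begin{equation}\label{sin}
\int(3\phi^2-\omega-1)\,q\sin x=0 .
\end{equation}
So $3\max\phi^2\ge1+\omega$, and the only constant in the closure of ${\cal K}$ is
the one at $\omega=1/2$. Also $\max\phi^2\le C(1+\omega)$. Otherwise a rescaling
would give a positive solution of $\nabla^2\phi=-\phi^3$ on the plane, where
positive superharmonic functions are constant. Moreover $\omega$ is bounded away
from zero on ${\cal K}$, since $\int\phi^3=\omega\int\phi$ would otherwise force
$\phi\to0$.

The local branch bifurcating at $\omega=1/2$ consists of points of ${\cal K}$ and
their translates by $(\pi,\pi)$. By the facts just proved, the same is true of
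the whole bifurcating continuum, and it meets no other bifurcation point.
Rabinowitz's alternative \cite{Rab} then shows that it contains points of
${\cal K}$ with arbitrarily large $\omega$. By Lyapunov--Schmidt reduction, the
set of solutions is locally a finite-dimensional real-analytic set. Such sets are
locally connected by arcs of finite length \cite{BM}. Hence each point of the
continuum is joined to $0$ by a path of solutions of finite length in $H^{s+2}$.

As $\omega\to\infty$ in ${\cal K}$, the functions
$\omega^{-1/2}\phi(\brho/\sqrt\omega)$ converge locally, along a subsequence, to a
bounded positive solution of $G(\Phi)=\Phi$ that is nonincreasing in $|x|$ and
$|y|$. Positivity of $q$ implies $-\nabla^2+1-3\Phi^2\ge0$ on the half-plane
$x>0$. The limit of $\Phi$ as $x\to\infty$ is $0$, $1$ or
$\sqrt2\,{\rm sech}\,y$, and this inequality excludes the last two. By symmetry
$\Phi$ vanishes at infinity, so $\Phi=R$ \cite{GNN,Kwong}. Monotonicity and the
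maximum principle give uniform exponential decay, so the convergence holds in
every Sobolev norm on the rescaled box.

The operator $\Lp$ has no kernel in our symmetry class. By the implicit function
theorem, for all large $\omega$ there is a unique solution $\phi_\omega$ in this
class near the rescaled soliton. It lies within $O(e^{-c_1\sqrt\omega})$ of the
soliton, and the norms of $\phi_\omega$ and $\partial_\omega\phi_\omega$ grow at
most like powers of $\omega$. By the convergence just shown, this branch meets
the continuum. We thus have a path of solutions from $0$ to $\phi_{A^2}$ of length
at most $A^C$.

Let $u(z)$ traverse this path at constant speed over the distance $\mu_0^{-5}$,
with the phase factor $\exp(i\int\omega\,dz)$. Over one more unit of distance,
interpolate linearly from $\phi_{A^2}$ to $AQ_0(A{\bf r})$; the two differ by less
than any power of $\epsilon$. Finally, take a smooth nondecreasing $\vartheta$ on
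$[0,1]$ that equals $0$ near $0$ and $1$ near $1$. In the variables of
(\ref{resc}), starting from $L=1/A$, set
\[
\gamma=\mu_0\vartheta(\mu_0\tau),\qquad\omega=1,\qquad
v=P_\beta e^{-i\gamma\rho^2/4},\qquad\beta=\gamma^2+\gamma_\tau,\qquad
0\le\tau\le1/\mu_0 .
\]
The left side of (\ref{resc}) is then
$i\beta_\tau\partial_\beta P_\beta\,e^{-i\gamma\rho^2/4}+O(\epsilon)=O(\mu_0^3)$,
and $L$ shrinks by a factor of at most $e$. So $u$ runs from $0$ to a seed $U$ in
a distance $T\le2\mu_0^{-5}$, and $|u|+|\nabla u|+|\partial_zu|\le B\equiv A^C$.
The force $f_u$ that makes $u$ an exact solution of the noise-free RNLS obeys
\begin{equation}\label{action}
\int_0^T\|f_u\|_{H^s}^2\,dz\le A^C(\mu_0^5+\epsilon^2T)\le A^C\mu_0^5 .
\end{equation}

It remains to keep the beam near $u$. Restart $z$ and $\zeta$ at $z_2$, and put
$w=\psi-u-\zeta$ and $K^2=12B^2T$. Apply the force $f=f_u-iK^2\Pi_Kw$, switching
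it off if $\|w\|_{H^1}$ reaches $\epsilon^{\nu/2}$. Then
\[
\partial_zw=-i{\cal A}w+a\epsilon\nabla^2w+{\cal R},\qquad
{\cal A}w=-\nabla^2w+K^2\Pi_Kw-2|u|^2w-u^2\bar w .
\]
The remainder ${\cal R}$ contains the terms linear in $\zeta$, the terms nonlinear
in $m=w+\zeta$, and the remaining terms with a factor $\epsilon$. On the event
(\ref{zeta}),
\[
\|{\cal R}\|_{H^1}\le CB^2\big[\epsilon^{2/5}
+(\|m\|_\infty+\|m\|_\infty^2)\|m\|_{H^1}\big].
\]
The form ${\cal F}=({\cal A}w,w)$ satisfies
${\cal F}\ge\frac12\|\nabla w\|^2+\frac14K^2\|w\|^2$. The term $-i{\cal A}w$ does
not change it, so
\[
\partial_z{\cal F}\le6B^2\|w\|^2-a\epsilon\|\nabla^2w\|^2+C\epsilon K^4\|w\|^2
+CK^2\|w\|_{H^1}\|{\cal R}\|_{H^1}.
\]
The first term is at most $2{\cal F}/T$. By (\ref{bg}), before the switch-off the
last term is at most
$a\epsilon\|\nabla^2w\|^2+CK^2B^2\epsilon^{3\nu/2}\ln(1/\epsilon)$. Thus
$\partial_z{\cal F}\le2{\cal F}/T+\epsilon^{7\nu/5}$, and (\ref{empty}) gives
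\[
{\cal F}\le C(K^2\epsilon^{2\nu}+T\epsilon^{7\nu/5})=o(\epsilon^\nu)
\qquad\text{for }z\le T .
\]
So with probability $1-o(1)$ there is no switch-off, and
$\|\psi(T)-U\|_{H^1}\le2\epsilon^{\nu/2}\le\mu_0^3$. The feedback costs at most
$C\sigma^{-2}TK^{4+2s}\epsilon^\nu\le\epsilon^{-1+\nu/2}$.

We can now combine the two steps. Once the seed is reached we remove the force and
apply (\ref{vol}). The whole process takes a distance less than $1/\epsilon$ and
succeeds with probability $1-o(1)$. By (\ref{cost}) and (\ref{action}) its total
cost is
\[
{\cal C}\le C\epsilon^{-1/2-\delta}+\epsilon^{-1+\nu/2}
+A^C\epsilon^{-1+4\delta}=o(\epsilon^{-1+7\delta/2}).
\]
Let ${\cal V}(h)$ now refer to $0\le z\le1/\epsilon$ and to (\ref{rnls}) with no
force. Stationarity gives
\[
\int_h^{2h}{\cal P}(h')\,dh'=\frac{\epsilon}{4\pi^2}\,\E{\cal V}(h)
\ge c_1\epsilon\,e^{-2{\cal C}}h^{-4}
\ge\exp(-\epsilon^{-1+7\delta/2})\,h^{-4}.
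\]
This completes the proof of (\ref{main}) and (\ref{mom}).

The first step also applies to the noise-free equation with a random input beam,
which includes the decaying turbulence of \cite{LV}. Let $\sigma=0$ and
$\psi(0)=\sum g_{\bf k}n_{\bf k}e^{i{\bf k}\cdot{\bf r}}$, with independent
standard complex Gaussians $n_{\bf k}$. Define ${\cal P}$ by averaging over the
box, the ensemble and $0\le z\le1/\epsilon$. \emph{Then, for the same range of $h$,}
\begin{equation}\label{decay}
\exp(-\epsilon^{-3\delta})\,h^{-4}\le\int_h^{2h}{\cal P}(h')\,dh'\le Ch^{-4}.
\end{equation}
The upper bound follows by integrating (\ref{balance}). For the lower bound put
$d=\mu_0^3$. The modes with $|{\bf k}|>d^{-1/2}$ have mean square $H^1$ norm
$o(d^2)$. The others all satisfy $|n_{\bf k}|\le c_1d$ with probability at least
$\exp[-Cd^{-1}\ln(1/d)]$. This bounds the probability that
$\|\psi(0)\|_{H^1}\le d$ from below. By the Cameron--Martin formula, centering the
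ball at a seed loses at most a factor $\exp(-A^C)$, and (\ref{vol}) then gives
(\ref{decay}). Since $\delta$ is arbitrarily small, the exponent is again $-5$ at
$h=\exp(\epsilon^{-\alpha})$, now for every $\alpha\in(0,1)$.

In conclusion, collapsing filaments make the tail as heavy as the power balance
allows. The factor multiplying $h^{-5}$, which had to be measured in \cite{LV},
contributes nothing to the exponent in the weak-absorption limit, for any $a$, $b$
and $c$. In particular, the $h^{-6}$ fit does not survive this limit. The result
is asymptotic and does not describe the moderate amplitudes seen in simulations at
$\epsilon=0.01$. Our lower bound counts only one route to collapse, so its
prefactor need not be sharp. Finding that prefactor, and treating the steady state
with no noise at all, remain open.

\end{document}
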